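\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{deft}{Definition}
\newtheorem*{notat}{Notations}
\newtheorem{rques}{Remarks}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\err}[1]{[\![#1]\!]}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{On the quasineutral Vlasov equation for electrons:\\ global weak solutions and an $h$-principle}
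\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the Debye length vanishes, the Vlasov--Poisson system for electrons formally reduces to Brenier's kinetic incompressible Euler equation. Two-stream instabilities make this equation ill-posed in Sobolev spaces, and the existence of global solutions for general data has remained open. We prove that, in dimension $d\ge2$, every compatible datum of finite energy which is not monokinetic has global weak solutions. No regularity or stability is assumed. The solutions are positive and continuous for $t>0$, they conserve the energy, and they are not unique. We also determine the closure of the set of solutions for weighted uniform convergence: it is defined by the local conservation of charge, momentum and energy alone. The same set describes the quasineutral limits of the Vlasov--Poisson system perturbed by a vanishing force. The proof is a convex integration scheme in phase space, based on resonant wave--particle interactions and phase mixing. The description of the closure is false in dimension one.
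\end{abstract}

\textbf{Keywords}: Quasineutral limit -- Kinetic incompressible Euler equation -- Global weak solutions -- Convex integration -- Phase mixing.

\section{Introduction}
\subsection{Presentation of the problem}

We are interested in the equation governing a quasineutral gas of electrons when the data are neither analytic nor stable.

\begin{notat}
The torus $\T^d=(\R/2\pi\mathbb Z)^d$ has measure one, and $\jv=(1+|v|^2)^{1/2}$.
\begin{itemize}
\item The moments of a function $f$ are $\M[f]=(\rho,j,\Pi,Q)=\int(1,v,v\otimes v,\frac12|v|^2v)f\,dv$. We set $e=\frac12\tr\Pi$.
\item $\chi$ is a smooth radial cut-off with values in $[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $2$, and $\chi_L=\chi(\cdot/L)$. We also fix a smooth probability density $\chi^0$ supported in the unit ball.
\item $\PP=\Id-\nabla\Delta^{-1}\dv$ is the Leray projector. For $d\geq2$, $\cR$ is a Fourier multiplier of order $-1$, with values in the symmetric traceless matrices, such that $\dv\cR u=u-\int u\,dx$ (see \cite{DS2}).
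\end{itemize}
\end{notat}

In a fixed uniform background of ions, and with a Debye length $\epsilon$, the electrons obey
\begin{equation}\label{VP}
\partial_tf_\epsilon+v\cdot\nabla_xf_\epsilon-\nabla V_\epsilon\cdot\nabla_vf_\epsilon=0,\qquad-\epsilon^2\Delta V_\epsilon=\int f_\epsilon\,dv-1 .
\end{equation}
Setting $\epsilon=0$ turns the potential into a pressure $p(t,x)$:
\begin{equation}\label{KE}
\left\{\begin{array}{l}
\cL_pf:=\partial_tf+v\cdot\nabla_xf-\nabla p\cdot\nabla_vf=0,\\[2pt]
\int f\,dv=1 .
\end{array}\right.
\end{equation}
This is the kinetic incompressible Euler equation of Brenier \cite{Br89}. For a superposition of cold beams, it is the multi-fluid system of Grenier \cite{Gr96}. Integration against $1$, $v$ and $|v|^2/2$ gives the conservation laws
\begin{equation}\label{CL}
\rho=1,\qquad\dv j=0,\qquad\partial_tj+\dv\Pi+\nabla p=0,\qquad\partial_te+\dv(Q+pj)=0 .
\end{equation}

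Our starting point is the work of Han-Kwan \cite{HK} on strongly magnetized electrons, where an anisotropic relative of \eqref{KE} is derived for analytic data and short times. Three obstructions are discussed there, all inherited from \eqref{KE}. Two-stream instabilities rule out a general Sobolev theory. Smooth multi-fluid solutions are not expected to be global, in view of \cite{Br97}. The relative entropy method breaks down as soon as there are two beams. This leaves two questions.
\begin{itemize}
\item Does the quasineutral model have solutions for general data, and for all times?
\item Which information, beyond \eqref{CL}, is stable when one passes to the limit?
\end{itemize}

Let us recall what is known. The limit in the first moment equations of \eqref{VP} was taken, up to defect measures, by Brenier and Grenier \cite{BG,Gr95}. Local solutions of \eqref{KE} exist for analytic data \cite{Gr96,BFJJ}. The limit is justified for such data \cite{Gr96}, for monokinetic data \cite{Br00,Mas}, and around symmetric monotone equilibria \cite{HKH}. For ions, Han-Kwan and Rousset \cite{HKR} treat Penrose stable Sobolev data, locally in time. Around unstable profiles the limit fails \cite{HKH,BEH} and \eqref{KE} is ill-posed \cite{HKN,Bar}. The least action principle \cite{Br99} produces generalized solutions, but for a two-point boundary value problem in time. As for the Cauchy problem, the absence of any global existence result is pointed out in the survey \cite{GPI}; see also \cite{Ia1} for a recent account of the subject. The usual compactness method is not available, because the energy gives no bound on $\nabla p$.

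We answer the first question for $d\ge2$ and all non-monokinetic data of finite energy. To the second one, the answer is that nothing beyond \eqref{CL} survives, even under uniform convergence, for limits of solutions of \eqref{KE} or of slightly forced solutions of \eqref{VP}.

The general strategy is convex integration, as developed for the Euler equation by De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}. Our theorems are kinetic counterparts of \cite{Wie,SW}. They do not follow from these works: a weak solution of the Euler equation gives no meaning to the product $f\nabla p$. For linear transport equations, convex integration was carried out by Modena and Sz\'ekelyhidi \cite{MS}, and we borrow from Cheskidov and Luo \cite{CL} the idea of concentrating the vector field in time. (For non-uniqueness in a forced Vlasov--Poisson equation, see \cite{Ia2}.) The new difficulty is that the force in \eqref{KE} is a gradient and does not depend on $v$, while the errors to be cancelled depend on $(t,x,v)$ in an arbitrary way. Moreover the density must remain equal to one.

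The mechanism is as follows. The free wave
\[
\vartheta(v)\sin\big(\lambda k\cdot(x-tv)\big)
\]
carries no charge if $\vartheta$ has zero integral on each hyperplane orthogonal to $k$. At time $0$ it resonates with a pressure pulse of wave vector $\lambda k$ and duration $1/\lambda$. This produces a mean flux in velocity proportional to $\vartheta(v)k$, as in the classical computation of the friction term in plasma collision operators. At times $|t|\gg1/\lambda$ the wave oscillates rapidly in $v$. It can therefore be switched on before the pulse, and off after it, by a very small flux. This small flux is the error left for the next step.

\subsection{Organization of the paper}

The results are stated in Section \ref{sec-res}. They rest on Proposition \ref{main}, which turns subsolutions into solutions and is proved in Section \ref{sec-main}. Section \ref{sec-clo} identifies the closure of the set of solutions. In Section \ref{sec-exi} we build a global subsolution for each datum. The role of the assumptions is examined in Section \ref{sec-sharp}. After a short conclusion, an appendix contains the proof of a decomposition lemma.

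\section{Statement of the results}\label{sec-res}

From now on $d\ge2$. We fix any $q\ge d+5$ and $\beta>0$, and we set
\[
B(v)=\beta\jv^{-q},\qquad\|u\|=\sup_{x,v}|u|/B .
\]
Let $X$ be the space of continuous functions $u(x,v)$ such that $\jv^{q-1}u\to0$ uniformly as $|v|\to\infty$, with norm $\sup\jv^{q-1}|u|$. Let $\cS_m$ be the space of smooth functions of $(x,v)$, or of $(t,x,v)$ with $t$ in a compact interval, which are $O(\jv^{-m})$ together with all their derivatives.

\begin{deft}
A \emph{weak solution} on an interval $I$ is a pair
\[
0\le f\in\mathcal C(I;X),\qquad p\in\mathcal C(I\times\T^d)\cap L^1_{loc}(I;\mathcal C^1(\T^d))
\]
which satisfies \eqref{KE} in the sense of distributions, the force term being $-\dv_v(f\nabla p)$.
\end{deft}

Thus $f\nabla p$ is a locally integrable function, and there is no defect measure. Testing against $\chi_L(v)(1,v,|v|^2)$ and letting $L\to\infty$ shows that weak solutions satisfy \eqref{CL}.

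\begin{thm}\label{exi}
Let $f_0(x,dv)$ be a measurable family of probability measures, with current $j_0$, such that
\[
\mathcal E_0:=\frac12\iint|v|^2f_0<\infty,\qquad\dv j_0=0,\qquad D_0:=\frac1d\iint|v-j_0(x)|^2f_0>0 .
\]
Then there are uncountably many weak solutions on $]0,+\infty[$ with $f>0$, with constant energy $\mathcal E_0$, and such that
\begin{equation}\label{data}
\int\varphi(v)f(t,x,v)\,dv\ \xrightarrow[t\to0]{}\ \int\varphi(v)f_0(x,dv)\quad\text{strongly in }L^1(\T^d)
\end{equation}
for every continuous $\varphi=O(\jv^2)$. Furthermore:
\begin{enumerate}
\item[(i)] If $f_0\in L^1$, then $\jv^2(f(t)-f_0)\to0$ in $L^1(\T^d\times\R^d)$.
\item[(ii)] Suppose that $f_0\in L^\infty$ is not of the form $\Phi(|v-j_0(x)|)$ with $\Phi$ nonincreasing. Then the solutions can be chosen so that, for all $t>0$,
\[
\|f(t)\|_{L^\infty}<\|f_0\|_{L^\infty},\qquad\iint f(t)\log f(t)<\iint f_0\log f_0 .
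\]
\item[(iii)] If $f_0>0$ and $f_0-B\in\cS_{q+3}$, there are uncountably many weak solutions on $[0,+\infty[$ with $f(0)=f_0$. In particular their force is integrable up to $t=0$.
\end{enumerate}
\end{thm}

\begin{rques}\
\begin{itemize}
\item The theorem covers several cold beams with merely square integrable velocities, as well as the double water-bag of Grenier's instability example recalled in \cite[Theorem 1.1]{HK}. In (iii), the profile on a bounded set of velocities may be as unstable as one wishes.
\item Outside case (iii), we do not claim that the force is integrable near $t=0$.
\end{itemize}
\end{rques}

The second theorem is an $h$-principle.

\begin{thm}\label{clo}
Let $0\le\bar f\in\mathcal C([0,T];X)$ and $\bar p\in\mathcal C([0,T]\times\T^d)$. The following are equivalent, limits being taken in these two spaces.
\begin{enumerate}
\item[(a)] The pair $(\bar f,\bar p)$ satisfies \eqref{CL} in the sense of distributions.
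\item[(b)] It is a limit of weak solutions of \eqref{KE} on $[0,T]$.
\item[(c)] It is the limit, as $\epsilon\to0$, of smooth solutions $(f_\epsilon,V_\epsilon)$, with $f_\epsilon>0$, of
\begin{equation}\label{VPf}
\partial_tf_\epsilon+v\cdot\nabla_xf_\epsilon+\dv_v\big((A_\epsilon-\nabla V_\epsilon)f_\epsilon\big)=0,\qquad-\epsilon^2\Delta V_\epsilon=\int f_\epsilon\,dv-1,
\end{equation}
where $A_\epsilon(t,x,v)\to0$ in $L^1(0,T;L^\infty)$ and $\epsilon\nabla V_\epsilon\to0$ uniformly.
\end{enumerate}
\end{thm}

\begin{rques}\
\begin{itemize}
\item Any continuous path $t\mapsto\mu(t,v)$ of homogeneous probability densities in $X$, with fixed momentum and energy, satisfies (a). Thus collisionless solutions can follow the relaxation of two streams to a Maxwellian, or the reverse evolution, as closely as desired.
\item If $(u,\bar p)$ is a smooth solution of the incompressible Euler equation and $\mu\in X$ is a radial probability density, then $\bar f=\mu(v-u(t,x))$ satisfies (a).
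\end{itemize}
\end{rques}

\begin{deft}
A \emph{subsolution} on a compact interval is a smooth pair $(f,p)$ satisfying \eqref{CL}, with $f>0$ and $f-B\in\cS_{q+3}$.
\end{deft}

\begin{prop}\label{main}
Let $(\bar f,\bar p)$ be a subsolution on $I=[t_0,t_1]$, and let $\eta>0$. There is a weak solution $(f,p)$ on $I$, equal to $(\bar f,\bar p)$ at times $t_0$ and $t_1$, such that $f>0$, $|f-\bar f|\le\eta B$ and $|p-\bar p|\le\eta$.
\end{prop}

\section{Proof of Proposition \ref{main}}\label{sec-main}

\subsection{Measure of the error}

For a function $S(t,x,v)$, we set
\[
\err S=\inf\int_I\big(\|R\|+\|\nabla P\|_{L^\infty}+\|\jv r\|\big)\,dt ,
\]
where the infimum is over all decompositions
\begin{equation}\label{dec}
S=\dv_v(R-B\nabla P)+r,\qquad R\in\cS_{q+1},\quad r\in\cS_{q+2},\quad P(t,x)\text{ smooth}.
\end{equation}
A smooth pair $(f,p)$ is called \emph{admissible} if it satisfies \eqref{CL}, $f>0$, $f-B\in\cS_{q+2}$ and $\err{\cL_pf}<\infty$. Subsolutions are admissible: take $P=p$.

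We use three elementary operators.

The first one prescribes moments. We fix a linear map $\Lambda$ which sends $m=(\rho,j,\Pi,Q)$, with $\Pi$ symmetric, to a smooth function $\Lambda m$ supported in the unit ball, with $\M[\Lambda m]=m$.

The second one is Bogovski\u\i's operator \cite{Bog},
\[
\cB r(v)=-\int\chi^0(v-h)\,h\int_0^\infty r(v+sh)(1+s)^{d-1}\,ds\,dh,\qquad\dv_v\cB r=r-\chi^0\!\int r\,dv .
\]
The formula shows that $\cB$ maps $\cS_{q+2}$ to $\cS_{q+1}$ and that $\|\cB r\|\le C\|\jv r\|$. It also preserves the property of being supported in a centered ball of radius at least one, and it is bounded in each $\mathcal C^n$ on such functions.

The third one truncates fluxes. We say that a flux $R$ is \emph{conservative} if $\int R\,dv=0$ and $\int v\cdot R\,dv=0$. Let $\Lambda'(a,b)$ be a smooth flux supported in the unit ball, linear in $(a,b)\in\R^d\times\R$, for which these two integrals equal $a$ and $b$. For conservative $R$ and $L\ge1$, the flux
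\[
R^{[L]}=\chi_LR-L^{-d}\Lambda'\Big(\int\chi_LR\,dv,\ \frac1L\int\chi_L\,v\cdot R\,dv\Big)\Big(\frac vL\Big)
\]
is conservative and supported in $|v|\le2L$. In the two integrals, $\chi_L$ can be replaced by $\chi_L-1$. Hence
\begin{equation}\label{trunc}
|R^{[2L]}-R^{[L]}|\le C\|R\|L^{-q},\qquad\text{and}\qquad\|R^{[L]}-R\|=O(1/L)\ \text{ if }R\in\cS_{q+1}.
\end{equation}

We first reduce to compactly supported errors.

\begin{lem}\label{prep}
Let $(f,p)$ be admissible with $\err{\cL_pf}<\delta$, and let $\sigma>0$. There are an admissible pair $(f_1,p)$, with $f_1=f$ near $\partial I$ and $|f_1-f|\le\sigma B$, and a conservative flux $R\in\mathcal C_c^\infty(]t_0,t_1[\times\T^d\times\R^d)$, such that
\[
\int_I\|R\|\,dt\le C\delta,\qquad\err{\cL_pf_1-\dv_vR}\le\sigma .
\]
The constant $C$ depends only on $d$ and $B$.
\end{lem}

\begin{proof}
Take a decomposition $(R_0,P,r)$ of $\cL_pf$ as in \eqref{dec}, of cost less than $\delta$. Write $\nabla B=vB_1$, so that $B_1\in\cS_{q+2}$. Since $\chi$ is radial, $\chi_L\nabla B=\nabla\widetilde B_L$ for a compactly supported function with $0\le\widetilde B_L\le B$. Let $\psi,\psi_1$ be cut-offs in $]t_0,t_1[$ with values in $[0,1]$, such that $\psi=1$ on the support of $\psi_1$. We set
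\[
f_1=f+\psi P\,\big((1-\chi_L)B_1-\Lambda\M[(1-\chi_L)B_1]\big).
\]
This does not change the moments, and $\|f_1-f\|\to0$ as $L\to\infty$. We have
\[
\cL_pf_1=\dv_v\big(R_0-\psi\widetilde B_L\nabla P-(1-\psi)B\nabla P\big)+r+r_L,
\]
where $r_L\in\cS_{q+2}$ and $\sup_t\|\jv r_L\|\to0$. By \eqref{CL}, $\int(r+r_L)\,dv=0$. Therefore
\[
\cL_pf_1=\dv_v\big(R_1-(1-\psi)B\nabla P\big),\qquad R_1=R_0-\psi\widetilde B_L\nabla P+\cB(r+r_L)\in\cS_{q+1}.
\]
For $L$ large, $\int_I\|R_1\|\,dt\le C\delta$, and $\sup_t\|R_1\|$ is bounded independently of $\psi$. By \eqref{CL} again, $R_1$ is conservative where $\psi=1$. We take $R=\psi_1R_1^{[L']}$, choosing first $\int_I(1-\psi_1)\,dt$ small, then $L$ large, then $L'$ large.
\end{proof}

For $k\in\mathbb Z^d\setminus\{0\}$, we write $\partial_k=k\cdot\nabla_v$. A function of $v$ is called \emph{$k$-neutral} if its integral on each hyperplane $\{k\cdot v=c\}$ is zero. This property is preserved by $\partial_k$ and by multiplication by functions of $k\cdot v$. If $\theta$ is $k$-neutral, the flux $\theta k$ is conservative. The next lemma, proved in the appendix, is a converse. We denote by $\mathcal K$ the finite set of vectors $\mathbf e_a$ and $\mathbf e_a\pm\mathbf e_b$, $a\ne b$, built on the canonical basis.

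\begin{lem}\label{decomp}
Let $R\in\mathcal C_c^\infty(]t_0,t_1[\times\T^d\times\R^d)$ be conservative. There are $k$-neutral functions $\theta_k$ in the same space such that
\[
\dv_vR=\sum_{k\in\mathcal K}\partial_k\theta_k,\qquad\|\theta_k(t)\|\le C\|R(t)\|,
\]
where $C$ depends only on $d$ and $q$.
\end{lem}

\subsection{Description of a pulse}

Fix $k\in\mathcal K$. A pulse centered at time $t_*$ is described in the variables
\[
s=\lambda(t-t_*),\qquad y=\lambda k\cdot x,\qquad w=k\cdot v,\qquad\lambda\in\mathbb N .
\]
Its pressure is $a\gamma(s)\cos y$, where $a$ is small and $\gamma\in\mathcal C_c^\infty(]-1,1[)$ is an even probability density. We set $\phi(w)=\int\gamma(s)\cos(sw)\,ds$. In this section, $\bar u$ and $u^*=u-\bar u$ denote the mean in $y$ of a function $u$ and its oscillating part. The next lemma gives the response, at first order in $a$, of a background $F$ and of a free wave $u_0$. The variables $(t,x)$ are only parameters.

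\begin{lem}\label{pulse}
Let $F(t,x,v)$ be smooth and equal to $B$ for large $|v|$. Let $\vartheta(x,v)$ be smooth, compactly supported and $k$-neutral, and set $u_0=\vartheta\sin(y-sw)$. There is a smooth function $u_1(t,x,s,y,v)$ such that
\begin{gather}
(\partial_s+w\partial_y)u_1=-\gamma(s)\sin y\ \partial_k(F+u_0),\qquad\int u_1\,dv=\int wu_1\,dv=0,\label{cell}\\
\bar u_1=-\frac12\partial_k\Big(\vartheta\int_{-\infty}^s\gamma(r)\cos(rw)\,dr\Big).\label{mean}
\end{gather}
Moreover:
\begin{enumerate}
\item[(i)] For bounded $s$, $u_1$ is the sum of a Schwartz function of $v$ and of a function independent of $(t,x)$ which is $O(\jv^{-q-2})$ with all its derivatives.
\item[(ii)] For $\pm s\ge1$, $u_1^*=\sum_{0<|n|\le2}c_n^\pm(t,x,v)e^{in(y-sw)}$, with $w^lc_n^\pm\in\cS_{q+2}$ for all $l\ge0$.
\end{enumerate}
The bounds depend on $\vartheta$ only through its support and its $\mathcal C^n$ norms.
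\end{lem}

\begin{proof}
We first take the solution of the transport equation in \eqref{cell} which vanishes for $s\le-1$. The part due to $u_0$ is compactly supported in $v$ and $k$-neutral, so its density is zero. It has the modes $0,\pm2$ in $y$. Its mean is \eqref{mean}, because the mean of $\sin y\sin(y-sw)$ is $\frac12\cos(sw)$.

The part due to $F$ is $\operatorname{Im}(e^{iy}h)$, where
\[
h=-\partial_kF\int_0^\infty\gamma(s-r)e^{-irw}\,dr .
\]
For $s\ge1$, we have $h=-\phi(w)e^{-isw}\partial_kF$, and $\phi$ is a Schwartz function. Since $\partial_kB=wB_1$, an integration by parts in $r$ shows that the contribution of $B$ is $O(\jv^{-q-2})$ with all its derivatives.

The density
\[
n(s)=\int h\,dv=-\int_0^\infty\gamma(s-r)\,\widehat{\partial_kF}(rk)\,dr
\]
is a Schwartz function of $s$, because $\widehat{\partial_kF}$ is bounded and rapidly decreasing. Hence there is a Schwartz function $c(v)$, smooth in $(t,x)$, with $\hat c(sk)=n(s)$. We subtract the free wave $\operatorname{Im}(ce^{i(y-sw)})$. The result $u_1$ has zero density and satisfies (i) and (ii).

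Finally, integrating the equation in $v$ gives $\partial_y\int wu_1\,dv=0$, while $\int w\bar u_1\,dv=0$ by \eqref{mean}.
\end{proof}

\subsection{Reduction of the error}

\begin{prop}\label{step}
Let $(f,p)$ be admissible, with $\err{\cL_pf}<\delta$. Let $0<\kappa<\inf f/B$ and $\delta'>0$. There is an admissible pair $(\tilde f,\tilde p)$, equal to $(f,p)$ near $\partial I$, such that
\[
|\tilde f-f|\le\kappa B,\qquad|\tilde p-p|\le\delta',\qquad\int_I\|\nabla(\tilde p-p)\|_{L^\infty}dt\le C_0\frac\delta\kappa,\qquad\err{\cL_{\tilde p}\tilde f}<\delta' .
\]
The constant $C_0$ depends only on $d$ and $B$.
\end{prop}

\begin{proof}
We use four parameters, chosen in this order: $\sigma$ small, $\tau$ small, $M$ large and $\lambda$ large. The constant in $O(\tau)$, $O(1/M)$ or $O(1/\lambda)$ may depend on the data and on the parameters chosen earlier, but not on those chosen later.

\medskip\noindent\textbf{Step 1: The ansatz.}
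We apply Lemma \ref{prep}, and we write $f$ again for $f_1$. This gives a flux $R$, which we decompose by Lemma \ref{decomp}. For $L$ large, the function
\[
F=B+\chi_L(f-B)+\Lambda\M[(1-\chi_L)(f-B)]
\]
satisfies $|F-f|\le\sigma B$, and it has the same moments as $f$. We take the support of $\gamma$ so small that $\phi(k\cdot v)\ge\frac12$ on a ball containing the velocity supports of all the $\theta_k$.

Divide $I$ into intervals $I_i$ of length $\tau$, and discard those on which all the $\theta_k$ vanish. In the interior of each remaining $I_i$ we place one pulse for each $k\in\mathcal K$, at distinct times, with
\[
a=\frac{C_1}\kappa\int_{I_i}\Big(\|R\|+\frac\delta{|I|}\Big)dt,\qquad\vartheta=-\frac2{a\,\phi(k\cdot v)}\int_{I_i}\theta_k\,dt .
\]
We omit the indices $(i,k)$, and $\sum$ denotes the sum over all pulses. For a suitable $C_1=C_1(d,B)$,
\begin{equation}\label{sizes}
\|\vartheta\|\le\kappa/2,\qquad\sum a\le C\delta/\kappa .
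\end{equation}
Each $a$ is comparable to $\tau$, so the functions $\vartheta$ are bounded in every $\mathcal C^n$ independently of $\tau$. By Lemma \ref{pulse}, $\|u_1\|$ is bounded independently of $s$ and $\tau$.

By \eqref{mean}, $a\bar u_1$ goes from $0$ to $\int_{I_i}\partial_k\theta_k\,dt$ across the pulse. Consequently the function
\[
z=\sum a\bar u_1-\int_{t_0}^t\dv_vR\,dt'
\]
vanishes at the endpoints of each $I_i$. It has a fixed compact support in $v$, and zero density, current and energy. In every $\mathcal C^n_{x,v}$, it is $O(\tau)$, and $\partial_tz$ is bounded in $L^1(I)$ independently of $\tau$ and $\lambda$. We set
\begin{gather*}
U=\chi(s/M)\,(u_0+au_1^*),\qquad p_z=-\Delta^{-1}\dv\dv\Pi[z],\\
f^\flat=f+z+\sum U,\qquad\tilde p=p+p_z+\sum a\gamma(s)\cos y .
\end{gather*}
For $\lambda$ large the windows $|s|\le2M$ are disjoint, and each lies in its interval $I_i$. The density of $f^\flat$ is exactly one. By \eqref{sizes},
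\begin{equation}\label{est}
\|f^\flat-f\|\le\frac\kappa2+O(\tau),\qquad|\tilde p-p|=O(\tau),\qquad\int_I\|\nabla(\tilde p-p)\|_{L^\infty}dt\le C\frac\delta\kappa+O(\tau).
\end{equation}
Moreover $\nabla_{t,x}\tilde p$ is bounded in $L^1_tL^\infty_x$ independently of $\tau,M,\lambda$. The pressure will not be modified any more.

\medskip\noindent\textbf{Step 2: The new error.}
By \eqref{cell}, $\cL_{\tilde p}f^\flat=S_1+S_2+\sum(S_3+S_4+S_5)$, where
\begin{align*}
S_1&=\cL_pf-\dv_vR,\\
S_2&=v\cdot\nabla_xz-\nabla(p+p_z)\cdot\nabla_vz-\nabla p_z\cdot\nabla_vf,\\
S_3&=\lambda a\gamma(s)\sin y\ \partial_k\big(f-F+z+au_1^*\big),\\
S_4&=\lambda M^{-1}\chi'(s/M)\,(u_0+au_1^*),\\
S_5&=\big(\partial_t+v\cdot\nabla_x-\nabla(p+p_z)\cdot\nabla_v\big)U .
\end{align*}
In $S_5$, the derivatives are taken at fixed $(s,y)$.

We have $\err{S_1}\le\sigma$, and $\err{S_2}=O(\tau)$ by taking $P=p_z$ in \eqref{dec}. The term $S_3$ is in flux form, and $\int\lambda\gamma(s)\,dt=1$. Hence
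\[
\sum\err{S_3}\le C\delta\sigma/\kappa+O(\tau).
\]
The term $S_4$ lives where $M\le|s|\le2M$, and there we use phase mixing. By Lemma \ref{pulse} (ii) and the identity
\[
c\,e^{-insw}=\frac i{ns|k|^2}\Big(\partial_k\big(c\,e^{-insw}\big)-(\partial_kc)\,e^{-insw}\Big),
\]
we get $\sum\err{S_4}=O(1/M)$. Finally, by Lemma \ref{pulse} (i), the operator $v\cdot\nabla_x$ in $S_5$ only acts on Schwartz functions. Thus $S_5\in\cS_{q+2}$, with $\|\jv S_5\|$ bounded independently of $\lambda$, and $\sum\err{S_5}=O(1/\lambda)$.

The error is therefore as small as we wish. It remains to restore \eqref{CL} exactly. Consider the defects
\[
(\mathfrak a,\mathfrak b,\mathfrak c)=\int\big(1,v,\tfrac12|v|^2\big)\,\cL_{\tilde p}f^\flat\,dv .
\]
The term $S_1$ does not contribute. Neither does $S_3$, because $f-F+z+au_1^*$ has zero integral against $1$ and $w$. The contribution of $S_2$ is
\[
\big(0,\ \PP\dv\Pi[z],\ \dv Q[z]+j[f]\cdot\nabla p_z\big),
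\]
which is $O(\tau)$ in every $\mathcal C^n_x$.

We shall add to $f^\flat$ correctors $\Lambda m$, with $m=(0,j',\Pi',Q')(t,x)$. Such a corrector changes the defects by
\begin{equation}\label{change}
\big(\dv j',\quad\partial_tj'+\dv\Pi',\quad\tfrac12\partial_t\tr\Pi'+\dv Q'+j'\cdot\nabla\tilde p\big),
\end{equation}
and it changes the error by
\begin{equation}\label{cost}
\err{\cL_{\tilde p}\Lambda m}\le C\int_I\big(\|\nabla_{t,x}m\|_{L^\infty}+\|m\|_{L^\infty}\|\nabla\tilde p\|_{L^\infty}\big)\,dt .
\end{equation}

\medskip\noindent\textbf{Step 3: Correction of the oscillating defects.}
We work in one window. Let us call \emph{small profile} a finite sum $c=\sum_{n\ge0}\lambda^{-n}c_n(t,x,s,y)$ with the following properties. The $c_n$ are smooth, independent of $\lambda$, supported in $|s|\le2M$, and of zero mean in $y$. The leading term $c_0$ is supported in $|s|\ge M$, and is $O(M^{-\infty})$ with all its derivatives. By Lemma \ref{pulse} (ii) and repeated integration by parts in $v$, the defects due to $S_4+S_5$ are $\lambda$ times small profiles.

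Given a scalar small profile $c$, there is a vector-valued small profile $Y$ such that
\begin{equation}\label{osc}
\dv Y=-\lambda c+\lambda^{-20}c',
\end{equation}
where $c'$ is another small profile. Indeed, the divergence acts on profiles as $\dv_x+\lambda k\cdot\partial_y$. The choice $Y=-k|k|^{-2}\partial_y^{-1}c$ leaves the remainder $\dv_xY$, and each repetition gains a factor $1/\lambda$. The same holds for vector-valued $c$, with $Y$ symmetric and traceless, since $Y\mapsto Yk$ maps these matrices onto $\R^d$.

We apply \eqref{osc} three times. We choose $j'$ to cancel the charge defect, then a traceless $\Pi'$ to cancel the oscillating momentum defect, then $Q'$ to cancel the oscillating energy defect. This is legitimate because the new terms in \eqref{change} have the required form. The terms $\partial_tj'$ and $j'\cdot\nabla(p+p_z)$ are $\lambda$ times small profiles. The term $j'\cdot\nabla(a\gamma\cos y)$ is of order one in $\lambda$, since the leading part of $j'$ vanishes on the support of $\gamma$. Its oscillating part is thus $\lambda$ times a small profile. Its mean in $y$ is $O(1/\lambda)$ in $L^1_t\mathcal C^2_x$, and we leave it in $\mathfrak c$.

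As functions of $(t,x)$, the remainders in \eqref{osc} are $O(\lambda^{n-20})$ in $\mathcal C^n$. We cancel them, up to their means in $x$, by applying successively $\nabla\Delta^{-1}$, $\cR$ and $\nabla\Delta^{-1}$. No mean is left in $\mathfrak a$, which is the divergence of the current.

By \eqref{cost}, the correctors of this step have size and cost $O(M^{-\infty})+O(1/\lambda)$. The defects now satisfy
\begin{equation}\label{slow}
\mathfrak a=0,\qquad\dv\mathfrak b=0,\qquad\|(\mathfrak b,\mathfrak c)\|_{L^1_t\mathcal C^2_x}=O(\tau)+O(1/\lambda).
\end{equation}

\medskip\noindent\textbf{Step 4: Correction of the slow defects.}
Nothing has been modified near $\partial I$. Hence the defects vanish there, and the total momentum and energy are the same at $t_0$ and $t_1$. Since the density is one and the current is divergence free, this means that $W=\int_I\mathfrak b\,dt$ and $W_1=\int_I\mathfrak c\,dt$ have zero mean in $x$. Fix a smooth $\psi(t)$, equal to $0$ near $t_0$ and to $1$ near $t_1$. The last corrector is given by
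\begin{align*}
j'&=\psi W-\int_{t_0}^t\mathfrak b\,dt',&\Pi'&=-\dot\psi\,\cR W+\frac2d\big(e'\,\Id-\cR\nabla e'\big),\\
e'&=\psi W_1-\int_{t_0}^t\mathfrak c\,dt',&Q'&=-\dot\psi\,\nabla\Delta^{-1}W_1-\tilde p\,j' .
\end{align*}
It vanishes near $\partial I$, and the corresponding quantity \eqref{change} is $(0,-\mathfrak b,-\mathfrak c)$. By \eqref{cost}, \eqref{slow} and the bound on $\nabla_{t,x}\tilde p$, its size and cost are $O(\tau)+O(1/\lambda)$.

The resulting pair $(\tilde f,\tilde p)$ satisfies \eqref{CL}, and $\tilde f-B\in\cS_{q+2}$. The announced bounds follow from \eqref{est} and Step 2. Finally $\tilde f>0$, because $\kappa<\inf f/B$.
\end{proof}

\subsection{Iteration scheme}

We start from $(f^0,p^0)=(\bar f,\bar p)$, and we fix $\delta_0>\err{\cL_{\bar p}\bar f}$ and $0<\kappa<\min(\eta,\frac12\inf\bar f/B)$. Set $\kappa_n=2^{-n-1}\kappa$ for $n\ge0$ and $\delta_n=4^{-n}\eta$ for $n\ge1$. We obtain $(f^{n+1},p^{n+1})$ from $(f^n,p^n)$ by Proposition \ref{step}, with parameters $(\delta_n,\kappa_n,\delta_{n+1})$. This is possible since $f^n\ge\bar f-\kappa B$ at each stage.

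The sequences $f^n/B$ and $p^n$ converge uniformly. Since $\sum\delta_n/\kappa_n<\infty$, the sequence $\nabla p^n$ converges in $L^1(I;\mathcal C^0)$. Finally $\cL_{p^n}f^n\to0$ in the sense of distributions. The limit is a weak solution with the required properties, and Proposition \ref{main} is proved. \qed

\section{Proof of Theorem \ref{clo}}\label{sec-clo}

We need a way of adjusting moments which preserves positivity.

\begin{lem}\label{gram}
On a compact time interval, let $f_n$ be smooth, positive and equal to $B$ for large $|v|$. Assume that $f_n$ converges locally uniformly to a function of density one. Let $m_n(t,x)$ be smooth, with $m_n-\M[f_n]\to0$ uniformly. For $n$ large there is $f_n'$, smooth, positive and equal to $B$ for large $|v|$, such that $\M[f'_n]=m_n$ and $\sup_t\|f_n'-f_n\|\to0$.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the space of polynomials spanned by $1$, $v_a$, $v_av_b$ and $v_a|v|^2$. By compactness in $(t,x)$, for $L$ large and fixed, the quadratic forms $\varpi\mapsto\int\varpi^2\chi_Lf_n\,dv$ are uniformly positive definite on $\mathcal P$ for large $n$. So there is a unique $\varpi_n(t,x)\in\mathcal P$ such that $f_n'=f_n(1+\chi_L\varpi_n)$ has moments $m_n$. It is smooth in $(t,x)$ and tends to zero uniformly.
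\end{proof}

\subsection*{Step 1: (a) implies (b)}

The system \eqref{CL} is linear in $j$, $\mathsf S=\Pi+p\,\Id$, $e$ and $h=Q+pj$. Conversely, these quantities determine $p=(\tr\mathsf S-2e)/d$, then $\Pi$ and $Q$. We mollify those of $(\bar f,\bar p)$ in $(t,x)$ at scale $1/n$. We then compose with the increasing affine map from $[0,T]$ onto $[1/n,T-1/n]$, and multiply $\mathsf S$ and $h$ by its slope. This gives smooth solutions $(m_n,p_n)$ of \eqref{CL} on $[0,T]$, which converge uniformly to $(\M[\bar f],\bar p)$.

On the other hand, $\bar f$ is a limit in $\mathcal C([0,T];X)$ of smooth positive functions equal to $B$ for large $|v|$. Their moments converge uniformly, because $q-1>d+3$. By Lemma \ref{gram}, $(\bar f,\bar p)$ is a limit of subsolutions. Proposition \ref{main} then gives (b).

\subsection*{Step 2: (a) implies (c)}

Stopping the iteration after finitely many stages, we find admissible pairs $(f,p)$ in any given neighborhood of $(\bar f,\bar p)$, with $f\ge cB$ for a fixed $c>0$ and with $\err{\cL_pf}$ arbitrarily small. Set
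\[
V_\epsilon=p,\qquad f_\epsilon=f+\epsilon^2\Lambda(-\Delta p,\nabla\partial_tp,0,0).
\]
The Poisson equation holds, and $\int\cL_pf_\epsilon\,dv=0$. Using $\cB$, we can write $\cL_pf_\epsilon=\dv_vR_\epsilon$ with
\[
\int_0^T\|R_\epsilon\|\,dt\le C\err{\cL_pf}+O(\epsilon^2).
\]
For small $\epsilon$, \eqref{VPf} holds with $A_\epsilon=-R_\epsilon/f_\epsilon$. A diagonal argument gives (c).

\subsection*{Step 3: The converse implications}

The laws \eqref{CL} are stable under uniform convergence of the moments and of the pressure. Hence (b) implies (a).

Assume (c). Then $\rho_\epsilon-1=-\epsilon^2\Delta V_\epsilon$ tends to zero, so the limit has density one and a divergence free current. The terms containing $A_\epsilon$ vanish in the limit. We pass to the limit in the momentum and energy equations by means of the identities
\begin{align*}
\rho_\epsilon\nabla V_\epsilon&=\nabla V_\epsilon-\epsilon^2\dv\big(\nabla V_\epsilon\otimes\nabla V_\epsilon-\tfrac12|\nabla V_\epsilon|^2\Id\big),\\
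j_\epsilon\cdot\nabla V_\epsilon&=\dv(V_\epsilon\,\PP j_\epsilon)+\tfrac12\partial_t|\epsilon\nabla V_\epsilon|^2 .
\end{align*}
The second one follows from $j_\epsilon-\PP j_\epsilon=\epsilon^2\partial_t\nabla V_\epsilon$. We obtain (a). \qed

\section{Proof of Theorem \ref{exi}}\label{sec-exi}

We look for a global solution of the momentum equation of the form
\begin{equation}\label{conv}
\bar f(t,x,\cdot)=g(t,x,\cdot)*_v\mathcal N\big(j(t,x),\Gamma(t,x)\big).
\end{equation}
Here $\mathcal N(j,\Gamma)$ is the Gaussian with mean $j$ and covariance $\Gamma>0$. The factor $g$ is a centered probability measure with covariance $\Sigma_g$. The functions $j$ and $\Gamma$ are smooth in $(t,x)$, and so is $\jv^2g$ for the total variation norm. We call $(j,g,\Gamma)$ a \emph{flow} if
\begin{equation}\label{flow}
\dv j=0,\qquad\partial_tj+\PP\dv\Pi=0,\qquad\int\tr\Pi\,dx=2\mathcal E_0,\qquad\text{where }\Pi=j\otimes j+\Sigma_g+\Gamma .
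\end{equation}
Note that $\PP\dv$ vanishes on multiples of the identity by scalar functions.

Let $g_0(x,\cdot)$ be the translate of $f_0(x,\cdot)$ with zero mean, and let $\Sigma_0(x)$ be its covariance. We also fix a radial probability measure $g_*$, with covariance $D_*\Id$, such that $D_*<D_0$. In general we take $g_*=\delta_0$. In case (ii), we take the radially nonincreasing function of $v$ which is equimeasurable with $g_0$ on $\T^d\times\R^d$. Among the subsets of $\T^d\times\R^d$ of given measure, the integral of $|v|^2$ is minimal only for the product of $\T^d$ with a centered ball. Applied to the level sets of $g_0\ne g_*$, this gives $D_*<D_0$.

\subsection*{Step 1: The initial layer}

Let $K\ge0$ be an even Schwartz function of integral one, whose Fourier transform is supported in the unit ball. Let $J_\ell$ be the convolution in $x$ with $\ell^{-d}K(\cdot/\ell)$. We take $\ell=t^{1/(d+2)}$, so that $\nabla J_\ell$ has norm $O(t^{-1/2})$ from $L^1$ to $L^2$. Given a smooth function $\omega(t)\in[0,1]$, we set
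\begin{gather*}
Y(t)=j_0-\int_0^t\PP\dv J_{\ell(t')}\big(j_0\otimes j_0+(1-\omega(t'))\Sigma_0\big)\,dt',\\
j=J_{t^2}Y,\qquad g=(1-\omega)J_{t^2}J_\ell\,g_0+\omega g_* .
\end{gather*}
These are smooth for $t>0$, and $j(t)$ is a divergence free trigonometric polynomial. We have $\partial_tj+\PP\dv(j\otimes j+\Sigma_g+Z)=0$, where
\[
Z=J_{t^2}J_\ell(j_0\otimes j_0)-j\otimes j-\cR(\partial_tJ_{t^2})Y .
\]
Now $\|Y-j_0\|_{L^2}=O(\sqrt t)$, and $\cR\,\partial_tJ_{t^2}$ has norm $O(t)$ on $L^2$. Hence $j\to j_0$ in $L^2$ and $\|Z\|_{L^1}\le\zeta(t)$, for a smooth positive function $\zeta$ which tends to zero with $t$ and does not depend on $\omega$. For small $t$, we choose $\omega=\sqrt\zeta$ and
\[
\Gamma=Z+\Big(\sqrt{|Z|^2+\zeta^2}+c(t)\Big)\Id,\qquad c=\omega(D_0-D_*)-\int\sqrt{|Z|^2+\zeta^2}\,dx .
\]
Then $c\ge\sqrt\zeta\,(D_0-D_*)-2\zeta>0$, so that $\Gamma>0$. The energy condition in \eqref{flow} holds, because $\int\tr Z\,dx=\|j_0\|_{L^2}^2-\|j\|_{L^2}^2$. We have built a flow for small $t>0$, with $\Gamma\to0$ in $L^1$ as $t\to0$.

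\subsection*{Step 2: Continuation for all times}

Denote this flow by $(j^-,g^-,\Gamma^-)$. Fix $t_1>0$ so small that $2\mathcal E_0-\|j^-(t_1)\|^2_{L^2}>dD_*$. Let $P_N$ be the projection on frequencies at most $N$. For $N$ large, we solve the Galerkin system
\[
\partial_tu+\PP P_N\dv(u\otimes u)=0,\qquad J_{1/N}\,u(t_1)=j^-(t_1),
\]
where $u(t_1)$ has the same finite spectrum as $j^-(t_1)$. The norm $\|u\|_{L^2}$ is conserved, so $u$ is global. This norm tends to $\|j^-(t_1)\|_{L^2}$ as $N\to\infty$. We can therefore fix $N$ such that
\[
c^+=\frac{2\mathcal E_0-\|u\|_{L^2}^2}d-D_*>0 .
\]
Since $J_{1/N}P_N=J_{1/N}$, the formulas
\[
j^+=J_{1/N}u,\qquad g^+=g_*,\qquad\Gamma^+=J_{1/N}(u\otimes u)-j^+\otimes j^++c^+\Id
\]
define a flow for all $t\ge t_1$. Here $\Gamma^+>0$ by Jensen's inequality.

To join the two flows, let $\psi(t)$ decrease from $1$ to $0$ in a short interval to the right of $t_1$. Set $j=\psi j^-+(1-\psi)j^+$, $g=\psi g^-+(1-\psi)g^+$ and
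\[
\Gamma=\psi\Gamma^-+(1-\psi)\Gamma^++\psi(1-\psi)(j^--j^+)^{\otimes2}-\dot\psi\,\cR(j^--j^+).
\]
Then \eqref{flow} holds. We have $j^--j^+=O(t-t_1)$, and $(t-t_1)\dot\psi$ can be made uniformly small by taking for $\psi$ a slowly varying function of $\log(t-t_1)$. Thus $\Gamma>0$, and we have a flow on $]0,+\infty[$.

\subsection*{Step 3: Properties of $\bar f$}

The function \eqref{conv} is smooth and positive for $t>0$. From any sequence $t\to0$ we can extract a subsequence along which, for almost every $x$,
\[
j\to j_0,\qquad\Gamma\to0,\qquad g\to g_0\ \text{ narrowly}.
\]
Moreover $\tr\Pi\to|j_0|^2+\tr\Sigma_0$ in $L^1$. This gives \eqref{data} for $\bar f$. If $f_0\in L^1$, then $g\to g_0$ in $L^1$, whence $\bar f\to f_0$ in $L^1$. The weight $\jv^2$ can be added by Scheff\'e's lemma, the energy being constant.

In case (ii), convexity shows that the supremum of $g$ and $\iint g\log g$ do not exceed the corresponding quantities for $f_0$. The convolution with a Gaussian decreases both strictly. So $\bar f$ satisfies the strict inequalities of (ii).

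We shall measure perturbations of $\bar f$ in the norm
\[
|u|_*=\sup_x\int\jv^2|u|\,dv+\sup_{x,v}|u| .
\]
The map $t\mapsto\bar f(t)$ is continuous for this norm, and so is the entropy on nonnegative functions. Hence there is a continuous function $\eta(t)>0$, tending to zero with $t$, such that all the above properties hold for any $f\ge0$ with $|f(t)-\bar f(t)|_*\le3\eta(t)$.

\subsection*{Step 4: From the flow to weak solutions}

Set $p=-\Delta^{-1}\dv\dv\Pi$ and $Q=-pj-\nabla\Delta^{-1}\partial_te$. By \eqref{flow}, the moments $m=(1,j,\Pi,Q)$ and the pressure $p$ satisfy \eqref{CL}. We must give $\bar f$ the tail $B$ and the flux $Q$.

On a compact interval of positive times, $f_L=\chi_L\bar f+(1-\chi_L)B$ tends to $\bar f$ for $|\cdot|_*$, uniformly in $t$. Write $Q-Q[f_L]=\frac12\sum_a(c_a^+-c_a^-)\mathbf e_a$ with smooth functions $c_a^\pm(t,x)\ge0$, and add to $f_L$ the function
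\[
H^{-3}\sum_{a,\pm}c_a^\pm\,\chi^0(v\mp H\mathbf e_a).
\]
As $H\to\infty$, this term tends to zero for $|\cdot|_*$, while the flux of the sum tends to $Q$. Taking $H=H(L)$ large and applying Lemma \ref{gram}, we obtain subsolutions with moments $m$ which are arbitrarily close to $\bar f$. As they all have the same moments, we can combine them with a partition of unity in time. This gives a pair $(f^\sharp,p)$ which is a subsolution on each compact interval of $]0,+\infty[$, with $|f^\sharp-\bar f|_*\le\eta(t)$.

We apply Proposition \ref{main} on each interval $[2^n,2^{n+1}]$, $n\in\mathbb Z$, with enough accuracy to have $|f-f^\sharp|_*\le\eta(t)$. The pieces agree at the times $2^n$, where the energy is $\mathcal E_0$. They form a weak solution on $]0,+\infty[$ which satisfies \eqref{data}, (i) and (ii).

Before this last operation, we may add to $f^\sharp$ any small multiple of $\psi(t)\varphi(v)$, where $\psi$ and $\varphi\ne0$ are smooth and compactly supported, $\psi(1)\ne0$ and $\M[\varphi]=0$. Different multiples give solutions which differ at $t=1$. The same can be done at any time $2^n$.

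\subsection*{Step 5: Proof of (iii)}

Let $\M[f_0]=(1,j_0,\Pi_0,Q_0)$, $p_0=-\Delta^{-1}\dv\dv\Pi_0$ and $h_0=Q_0+p_0j_0$. The formulas
\[
j=j_0-t\,\PP\dv\Pi_0,\qquad\Pi=\Pi_0-\frac{2t}d(\dv h_0)\Id,\qquad p=-\Delta^{-1}\dv\dv\Pi,\qquad Q=h_0-pj
\]
define a smooth solution of \eqref{CL}. For small $t_1$, the function $f^\circ=f_0+\Lambda\big((1,j,\Pi,Q)-\M[f_0]\big)$ is positive on $[0,2t_1]$. It is therefore a subsolution with datum $f_0$.

Let $\psi(t)$ vanish near $0$ and equal $1$ for $t\ge t_1$, and let $j'=\psi(\Id-J_\ell)j$. We replace $j$ by $j-j'$ and $\Pi$ by $\Pi+\cR\partial_tj'$, keeping the formulas for $p$, $Q$ and $f^\circ$. For $\ell$ small, $f^\circ$ is still a subsolution, and $j(t_1)$ is now a trigonometric polynomial.

The triple $(j,\delta_0,\Pi-j\otimes j)$ is a flow, which we continue by Step 2. Step 4 gives $f^\sharp$. For $t\le t_1$, the subsolutions $f^\circ$ and $f^\sharp$ have the same $j$, $\Pi$ and $p$. A cut-off in time between them thus gives a subsolution on every interval $[0,T]$. We apply Proposition \ref{main} on the intervals $[n,n+1]$, $n\ge0$, and we obtain uncountably many solutions as in Step 4. \qed

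\section{Discussion on the sharpness of the results}\label{sec-sharp}

\subsection{On the dimension}

When $d=1$, the current of a weak solution is constant and $\partial_xp=-\partial_x\Pi$. Therefore
\[
\frac d{dt}\iint v^3f\,dv\,dx=-3\int\Pi\,\partial_xp\,dx=0 .
\]
A path of homogeneous profiles with fixed mass, momentum and energy, but with a varying third moment, satisfies \eqref{CL}. It cannot be a limit of weak solutions. So Theorem \ref{clo} is false in dimension one.

The same obstruction is present in the drift-fluid system of \cite{HK}. There the pressure depends only on the variable along the magnetic field, and $\int\rho\,\delta_{v=v_\parallel}\,dx_\perp$ solves \eqref{KE} in dimension one. Our results do not cover that system.

\subsection{On monokinetic data}

The condition $D_0>0$ cannot be removed from Theorem \ref{exi}. Let $u$ be a smooth solution of the incompressible Euler equation. Brenier's modulated energy computation \cite{Br00} uses only \eqref{CL}, and gives
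\[
\frac d{dt}\iint|v-u|^2f\le2\|\nabla u\|_{L^\infty}\iint|v-u|^2f .
\]
A solution starting from $\delta_{v=u(0,x)}$ thus remains a Dirac mass as long as $u$ is smooth. In contrast, no weak--strong uniqueness holds in our class as soon as $D_0>0$. This complements the observation of \cite[Section 5.4]{HK} that the method fails for several beams.

\subsection{On the regularity of the force}

If $\nabla p\in L^1_{loc}(I;W^{1,1})$, the solution is renormalized \cite{DL} and its entropy is constant. The solutions in Theorem \ref{exi} (ii) do not have constant entropy, so their force does not have this regularity.

Moreover, if the forces in Theorem \ref{clo} (b) are bounded in $L^1_{t,x}$ and $\bar p$ is smooth, then the limit solves \eqref{KE}. Hence, in general, they cannot be bounded.

\subsection{On the additional force in Theorem \ref{clo}}

We have not proved that one can take $A_\epsilon=0$ in (c). Nor have we proved that the solutions of Theorem \ref{exi} are limits of exact solutions of \eqref{VP}. The construction does not apply at fixed $\epsilon$, because a pulse would carry a charge of order $\epsilon^2\lambda^2a$, and positivity would be lost for large $\lambda$. What (c) shows is that an argument which tolerates a force vanishing in $L^1_tL^\infty_{x,v}$, as the modulated energy method does, cannot yield a general limit equation other than \eqref{CL}.

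\section{Conclusion}

In dimension at least two, two-stream instabilities do not prevent the existence of global solutions of the quasineutral model. Such solutions exist for all non-monokinetic data of finite energy, and they are continuous at positive times. In this class, however, the equation determines nothing beyond the conservation laws, up to arbitrarily small uniform errors. Global existence for general data in dimension one and for the magnetized model, and the description of the limits of the unforced system \eqref{VP} for general data, are not settled here.

\section{Appendix: Proof of Lemma \ref{decomp}}

All the operations below are linear and act only on $v$, so we omit $(t,x)$.

\subsection*{Reduction to the unit ball}

The flux $R$ is the finite sum of $R^{[1]}$ and of the conservative fluxes $R^{[2^{n+1}]}-R^{[2^n]}$, $n\ge0$. By \eqref{trunc}, these are bounded by $C\|R\|2^{-nq}$, and they are supported in $|v|\le2^{n+2}$. After a dilation and a summation in $n$, it is enough to treat a conservative flux supported in the unit ball, with $|R|\le1$. We must find functions $\theta_k$ which are bounded by $C$ and supported in a fixed ball. Let us call \emph{good} any sum $\sum_k\partial_k\theta_k$ with such $k$-neutral functions.

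\subsection*{Reduction to a smooth source}

For a function $u$, let $T_ku$ be the product of a function of $k\cdot v$ and of a fixed smooth compactly supported probability density on $k^\perp$, chosen so that $u-T_ku$ is $k$-neutral. If $k'$ is not parallel to $k$, the integrals of $T_ku$ on the hyperplanes orthogonal to $k'$ are given by a convolution with a fixed smooth kernel. Hence $T_{k'}T_k$ is bounded from $L^\infty$ to every $\mathcal C^n$, on functions with a given compact support.

For each index $a$, pick $b\ne a$ and set $k_\pm=\mathbf e_a\pm\mathbf e_b$. Modulo good terms,
\[
\partial_aR_a\equiv\partial_aT_{\mathbf e_a}R_a=\frac12\sum_\pm\partial_{k_\pm}T_{\mathbf e_a}R_a\equiv\frac12\sum_\pm\partial_{k_\pm}T_{k_\pm}T_{\mathbf e_a}R_a .
\]
Thus $\dv R$ is the sum of a good term and of a function $S$ which is supported in a fixed ball and bounded in every $\mathcal C^n$. Like $\dv R$ and all good terms, $S$ has zero integral against $1$, $v$ and $|v|^2$.

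\subsection*{The smooth source}

Applying $\cB$ twice, we write $S=\sum_{a,b}\partial_a\partial_bW_{ab}$. Then $\int\tr W=\frac12\int|v|^2S=0$, so that $\tr W=\sum_a\partial_aY_a$. The functions $W_{ab}$ and $Y_a$ are supported in a fixed ball and bounded in every $\mathcal C^n$.

If $k'\perp k$, then $\partial_{k'}u$ is $k$-neutral. Therefore, for $a\ne b$, the operators
\[
\partial_a\partial_b\qquad\text{and}\qquad\partial_a^2-\partial_b^2=(\partial_a+\partial_b)(\partial_a-\partial_b)
\]
produce good terms when applied to such functions. It follows that $S\equiv\partial_1^2\tr W=\sum_a\partial_1^2\partial_aY_a$. The terms with $a\ne1$ are good. So is the last one, since
\[
\partial_1^3=(\partial_1^2-\partial_2^2)\partial_1+(\partial_1\partial_2)\partial_2 .
\]
This completes the proof. \qed

\end{document}
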